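\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\K}{\operatorname{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sl}{\mathbb{S}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\Con}{\operatorname{Con}}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\TC}{\operatorname{TC}}
\newcommand{\TMF}{\mathit{TMF}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\can}{\operatorname{can}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\co}{\colon\thinspace}

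\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exa}[Thm]{Example}

\title{Tensor Categories and Supersingular Elliptic Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $K$-theory of $2$-vector bundles is the algebraic $K$-theory of a
$ku$-linear tensor category. It has chromatic height two, but it is not
an elliptic cohomology theory. We show that at odd primes another
$ku$-linear tensor category yields supersingular elliptic cohomology
itself. More generally, for every prime and every $n\geq1$, Morava
$E$-theory of height $n+1$ is the algebraic $K$-theory of a tensor
category of height $n$, as an $E_\infty$-ring and without any
localization. The $K(2)$-localization of $\TMF$ comes from a tensor
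category of height one precisely when $p\geq5$. Behind these results
lies a general criterion: an \'etale extension of a $K(n+1)$-localized
$K$-theory is again a $K$-theory if and only if the Adams operations
prime to $p$ extend to it.
\end{abstract}

\section{Introduction and main result}

The aim of this paper is to exhibit elliptic cohomology at a
supersingular curve, with all of its multiplicative structure, as the
$K$-theory of a category which lives one chromatic level further down.

Baas, B\"okstedt and Kro~\cite{BBK} examine the second order
$K$-theories attached to two notions of $2$-vector space. The
$2$-vector spaces of Baez and Crans give nothing beyond ordinary
$K$-theory. Those of Kapranov and Voevodsky give the $2$-vector bundles
of~\cite{BDR}, whose $K$-theory is represented by $\K(ku)$,
see~\cite{BDRR}. This spectrum has height two~\cite{Au}, and is for
that reason called a form of elliptic cohomology. But it is not complex
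orientable, so it has no formal group to compare with an elliptic curve.

The $2$-vector spaces enter this calculation through the $ku$-linear
category obtained by replacing each category of linear functors by its
$K$-theory spectrum. We therefore continue the search among such
categories. By a \emph{tensor category} we mean a small idempotent
complete stable $\infty$-category with a symmetric monoidal structure
which is exact in each variable. Its nonconnective $K$-theory $\K(\C)$
is an $E_\infty$-ring. We say that $\C$ has \emph{height at most $n$}
at the prime $p$ if its mapping spectra are $p$-local and $L_n^f$-local.

Without the tensor product there is no constraint: Ramzi, Sosnilo and
Winges show that every spectrum is the $K$-theory of a stable
category~\cite{RSW}. With it there are obstructions. For instance
$\mathit{tmf}$ is not the $K$-theory of a $ko$-linear tensor category,
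since there is no unital map $\K(ko)\to\mathit{tmf}$, see~\cite{AKAR}.
Our main theorem is the following.

\begin{Thm}\label{thm:main}
Let $p$ be a prime and $n\geq1$. Let $E$ be the Lubin--Tate spectrum of
the Honda formal group of height $n+1$ over $k=\mathbb F_{p^{n+1}}$.
\begin{itemize}
\item[i)] There is a tensor category $\C$ of height at most $n$ and an
equivalence of $E_\infty$-rings
\[
\K(\C)\simeq E.
\]
The same holds for $E^{hH}$, where $H$ is any finite subgroup of order
prime to $p$ of the extended Morava stabilizer group, and for the base
change $E(\kappa)$ of $E$ to any perfect field $\kappa\supseteq k$.
\item[ii)] If $n=1$ and $p$ is odd, then $E$ is the $K$-theory of a
$KU_p$-linear tensor category.
\item[iii)] The $E_\infty$-ring $L_{K(2)}\TMF$ is the $K$-theory of a
tensor category of height at most one if and only if $p\geq5$.
\end{itemize}
\end{Thm}

By Suslin's theorem the $K(1)$-local $K$-theory of $\mathbb C$ is
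$KU_p$. Ausoni and Rognes~\cite{AR} predicted that $E_{n+1}$ is in the
same way the localized $K$-theory of a separably closed object of height
$n$. Part i) provides a categorical substitute for such an object. For a
commutative ring spectrum of height $n$ it is known that the $K$-theory
\emph{maps to} a Lubin--Tate theory of height $n+1$, see~\cite{BSY}. The
closest realization theorem is due to Ramzi~\cite{Ra}, who finds rigid
tensor categories with $\K(\C)\simeq\operatorname{End}(\mathbf1)^{BS^1}$.
There the height does not increase.

We should say what the theorem does not give. It concerns the
supersingular part of elliptic cohomology, and integral $\TMF$ is not
reached. Our categories are built by attaching infinitely many cells,
and we do not claim that their objects are dualizable.

Sections~\ref{sect:tensor} and~\ref{sect:examples} fix the notation and
translate the theorem into the language of bundles. The technical work
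begins in Section~\ref{sect:adams}, where we construct Adams operations
$\psi^m$, for $m$ prime to $p$, on the $K(n+1)$-local $K$-theory of any
tensor category of height at most $n$.

In Section~\ref{sect:cells} we kill $K$-theory classes by pushouts of
free tensor categories. This method is taken from~\cite{Ra}. We
determine its effect exactly: a class is killed together with its Adams
conjugates, and nothing else happens. We also show how to dispense with
the localization.

In Section~\ref{sect:sphere} we map the $K$-theory of the local sphere
to $E$, and find out how the Adams operations act on this map. In
Section~\ref{sect:proof} we characterize the \'etale extensions which
are $K$-theories, Theorem~\ref{thm:general}, and deduce
Theorem~\ref{thm:main}.

\section{Tensor categories and their bundles}\label{sect:tensor}

From now on a \emph{category} is a small idempotent complete stable
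$\infty$-category. The free tensor category on $\A$ is
$\Sym\A=\bigoplus_r\Sym^r\A$, where
$\Sym^r\A=(\A^{\otimes r})_{h\Sigma_r}$. Rings and algebras are
$E_\infty$, except for group rings. A \emph{localizing invariant} takes
Verdier sequences to cofiber sequences and preserves filtered colimits.

Put $h=n+1$ and $L=L_{K(h)}$. Tensor products, colimits and free
algebras of $K(h)$-local spectra are formed $K(h)$-locally. Let $S$ be
the sphere spectrum, $\Sl=L_n^fS_{(p)}$ and $s=\tau_{\geq0}\Sl$. A
category is \emph{local} if it is a module over the idempotent algebra
$\Perf(\Sl)$. Thus the local tensor categories are those of height at
most $n$. We write
\[
F(\A)=L\K(\Sl\otimes\A)\qquad\text{and}\qquad R=L\K(\Sl).
\]
The letters $\ell$ and $m$ always denote positive integers prime to $p$.

A \emph{cyclotomic spectrum} is a connective spectrum $X$ with an
$S^1$-action and an equivariant map $\varphi\co X\to X^{tC_p}$. In this
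context we suppress $p$-completions. Then $\TC(X)$ is the fiber of
$\varphi-\can\co X^{hS^1}\to X^{tS^1}$, and the fiber of $\can$ is
$\Sigma X_{hS^1}$, see~\cite{NS}.

We use the following known results.
\begin{description}
\item[K1] The universal localizing invariant $U$ is symmetric monoidal,
and $\K(\A)$ is the spectrum of maps $\mathbf1\to U(\A)$. The functor
$U$ is a Dwyer--Kan localization. Every map $U(\A)\to U(\B)$ has the
form $U(w)^{-1}U(f)$, where $w$ is fully faithful and $U(w)$ is an
equivalence. Fully faithful functors are stable under
pushout~\cite{RSW}. The functor $\K$ is initial among lax symmetric
monoidal localizing invariants~\cite{BGT}. Likewise $F$ is initial among
those which take values in $K(h)$-local spectra and invert
$\A\to\Sl\otimes\A$.
\item[K2] A $T(n)\oplus T(h)$-equivalence of associative ring spectra
induces an equivalence on $L\K$. For connective ring spectra the trace
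$L\K\to L\TC$ is an equivalence~\cite{LMMT,CMNN}.
\item[K3] For a finite group $H$ the ring $\Sl^{tH}$ is $T(n)$-acyclic.
Norm maps for $H$ are equivalences in $T(h)$-local and in $K(h)$-local
spectra~\cite{Ku}.
\item[K4] The functor $\TC/p$ preserves colimits of (connective)
cyclotomic spectra~\cite{CMM}.
\end{description}

To a category $\C$ we associate Waldhausen's simplicial space
$S_\bullet\C$, for which we choose a good model. An
$S_\bullet\C$-bundle in the sense of~\cite[Section~6]{BBK} has a family
of objects $V_{\alpha\beta}$ of $\C$ over each double intersection of an
ordered open cover, a family of cofiber sequences
\[
V_{\alpha\beta}\to V_{\alpha\gamma}\to V_{\beta\gamma}
\]
over each triple intersection, and the higher coherences of these. The
realization of $S_\bullet\C$ is $\Omega^\infty\Sigma\tau_{\geq0}\K(\C)$.
So~\cite[Theorem~7.12]{BBK} gives:

\begin{Prop}\label{prop:bundles}
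If $\K_{-1}(\C)=0$ and $X$ is a CW complex, then the set
$\Con_{S_\bullet\C}(X)$ of concordance classes is naturally in bijection
with $\K(\C)^1(X)$.
\end{Prop}

\section{Examples}\label{sect:examples}

\begin{Exa}[A supersingular curve]\label{exa:curve}
Let $n=1$. Every supersingular elliptic curve has a model $C$ over
$k=\mathbb F_{p^2}$ whose Frobenius endomorphism is multiplication by
$p$. Its formal group is then the Honda formal group, and $E$ is the
elliptic spectrum of the universal deformation of $C$. For odd $p$,
Theorem~\ref{thm:main} and Proposition~\ref{prop:bundles} produce a
$KU_p$-linear tensor category $\C$ with
\[
\Con_{S_\bullet\C}(X)\cong E^1(X).
\]
The products and power operations of $E$ come from the tensor product of
$\C$. The $2$-vector spaces of Kapranov and Voevodsky map to the finite
sums of copies of the unit object.
\end{Exa}

\begin{Exa}[Topological modular forms]\label{exa:tmf}
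All geometric isomorphisms between the models of
Example~\ref{exa:curve} commute with Frobenius, so they are defined
over $k$. Hence $\operatorname{Spec}k$ is a Galois cover of each
component of the supersingular locus in the moduli stack. The Galois
group $H_C$ is the automorphism group of the pair $(k,C)$, and its order
divides $2|\operatorname{Aut}C|$. By the construction of $\TMF$,
see~\cite{TMF}, we get a finite product
\[
L_{K(2)}\TMF\simeq\prod_C E^{hH_C}.
\]
If $p\geq5$, all the groups $H_C$ have order prime to $p$. If $p$ is $2$
or $3$ there is a single factor, and it has torsion in even degrees,
namely $\eta^2$ and $\beta_1$ respectively.
\end{Exa}

\section{Adams operations}\label{sect:adams}

Following Atiyah~\cite{At}, we get $\psi^m$ by evaluating the $m$th
tensor power at an $m$-cycle. Multiplicative norms on algebraic
$K$-theory are constructed in much greater generality by Hilman and
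Ramzi~\cite{HR}. We need only a small part of that structure, and we
derive it directly.

\begin{Lem}\label{lem:filtration}
Let $\A'\subseteq\A$ be a full subcategory with quotient $\A''$.
\begin{itemize}
\item[i)] For a finite set $I$, the category $\A^{\otimes I}$ has an
equivariant filtration by full subcategories whose quotients are
$\bigoplus_{|J|=j}\A''^{\otimes J}\otimes\A'^{\otimes I\smallsetminus J}$.
\item[ii)] Let $\A'\to\D$ be a functor to a tensor category, and put
$\D\langle\A\rangle=\D\otimes_{\Sym\A'}\Sym\A$. Then $\D\langle\A\rangle$
is the union of full $\D$-submodules $\D=\D_0\subseteq\D_1\subseteq\cdots$,
natural in $\D$, with $\D_r/\D_{r-1}\simeq\D\otimes\Sym^r\A''$.
\end{itemize}
\end{Lem}

\begin{proof}
Both filtrations exist in any presentably symmetric monoidal
$\infty$-category. Each step is a pushout of a map obtained from an
iterated pushout product of $\A'\to\A$ by tensor products, sums and
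homotopy orbits. Pushouts and the last three operations preserve full
faithfulness. It remains to treat the pushout product of two inclusions
$\A'\subseteq\A$ and $\B'\subseteq\B$.

An ind-object of its source is a pair $y\in\Ind(\A'\otimes\B)$,
$z\in\Ind(\A\otimes\B')$ with a common coreflection $w$ in
$\Ind(\A'\otimes\B')$. It is sent to $y\amalg_wz$. The coreflection into
$\Ind(\A'\otimes\B)$ fixes $y$ and $w$ and takes $z$ to $w$, so it takes
$y\amalg_wz$ to $y$. In the same way we recover $z$. Hence the unit of
the adjunction is an equivalence.
\end{proof}

Let a finite group $H$ act on a local category $\B$. The norm
$\B_{hH}\to\B^{hH}$ is fully faithful, and the mapping spectra of its
quotient are $\Sl^{tH}$-modules. By \textbf{K2} and \textbf{K3} we may
therefore identify $F(\B_{hH})$ with $F(\B^{hH})$. The $p$-local
Burnside ring of $H$ acts on this spectrum.

We call a group \emph{tame} if it is cyclic of order prime to $p$. For a
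tame group $C$, let $e_C$ be the idempotent of its $p$-local Burnside
ring with mark $1$ at $C$ and mark $0$ at the proper subgroups. Put
$\Phi^C\B=e_CF(\B^{hC})$.

\begin{Prop}\label{prop:isotropy}
The transfers induce a natural equivalence
\[
\bigoplus_{(C)}(\Phi^C\B)_{hW_HC}\xrightarrow{\simeq}F(\B^{hH}),
\]
where $(C)$ runs over the conjugacy classes of tame subgroups of $H$,
and $W_HC$ is the Weyl group.
\end{Prop}

\begin{proof}
The spectra $\K(\B^{hJ})$, for $J\subseteq H$, are the fixed points of a
genuine $H$-spectrum. It is a module over the corresponding $H$-ring
spectrum for $\Perf(\Sl)$ with the trivial action~\cite{BGS,CMNN}. We
claim that $L$ kills the geometric $J$-fixed points of this ring unless
$J$ is tame. The same then holds for $\B$. The $p$-local Burnside
idempotents separate the conjugacy classes of subgroups of order prime
to $p$. They split our $H$-spectrum, $K(h)$-locally, into pieces with a
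single class $(C)$ of geometric isotropy, and the fixed points of such a
piece are $(\Phi^C\B)_{hW_HC}$.

The geometric $J$-fixed points are the cofiber of the assembly map from
the orbits $J/J'$ with $J'\neq J$. By the norm and \textbf{K2} we may
replace $\K(\Perf(\Sl)^{hJ'})$ by $\TC(s[J'])$. Now
$\THH(s[J'])=\THH(s)\otimes\Sigma^\infty_+\mathcal LBJ'$, where
$\mathcal L$ is the free loop space. The colimit of the spaces
$\mathcal LBJ'$ is the union of those components of $\mathcal LBJ$ which
belong to elements that do not generate $J$. By \textbf{K4} the cofiber
is $\TC(\THH(s)\otimes Q)$, where $Q$ is the suspension spectrum of the
remaining components.

If $J$ is not cyclic, then $Q=0$. If $p$ divides $|J|$, then no $p$th
power generates $J$. The Frobenius of $\mathcal LBJ$ comes from the
$p$th power map, so it is null on $Q$. The cofiber is then
$\Sigma(\THH(s)\otimes Q)_{hS^1}$, and $L$ kills it because $Ls=0$.
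\end{proof}

\begin{Lem}\label{lem:localizing}
Let a tame group $C$ act on a local category $\B$, and transitively on a
set $I$. Then $\A\mapsto\Phi^C(\B\otimes\A^{\otimes I})$ is a localizing
invariant.
\end{Lem}

\begin{proof}
Homotopy orbits preserve filtered colimits and Verdier sequences. The
intermediate quotients in Lemma~\ref{lem:filtration}.i) are induced from
proper subgroups of $C$, so $\Phi^C$ vanishes on them.
\end{proof}

Call a subgroup $H\subseteq\Sigma_m$ \emph{admissible} if the $m$-cycles
in $H$ form exactly one conjugacy class of $H$. The group $C$ generated
by such a cycle is then, up to conjugacy, the only transitive tame
subgroup, and its Weyl group is $W=(\Z/m)^\times$. A group is transitive
on $m$ points if and only if a given normal subgroup of $p$-power index
is. So there is a $p$-local Burnside idempotent $e_m$ with mark $1$ at
the transitive subgroups and mark $0$ at the others. We put
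\[
\Phi_H\B=e_mF(\B^{hH})\simeq(\Phi^C\B)_{hW}\simeq(\Phi^C\B)^{hW}.
\]
This functor is lax symmetric monoidal. If $\B$ is not local, we first
tensor it with $\Sl$.

\begin{Lem}\label{lem:inflation}
If an admissible group $H$ acts trivially on a local category $\B$, then
inflation $F(\B)\to\Phi_H\B$ is an equivalence.
\end{Lem}

\begin{proof}
Let $S'=S_{(p)}[\zeta_m]$, an \'etale extension of $S_{(p)}$. Assume
first that $\B$ is $S'$-linear. Then $\B^{hC}$ is a sum of copies of
$\B$ indexed by the character group $\hat C$, so
$F(\B^{hC})=F(\B)\otimes S[\hat C]$. The idempotent $e_C$ splits off
$F(\B)\otimes S'$, on which $W$ acts through the Galois action on $S'$.
The homotopy fixed points are $F(\B)$.

In general, let the Galois group $\Delta$ of $S'$ act on
$\B'=\B\otimes S'$. If $C'\neq1$ is a tame subgroup of $\Delta$, then
$e_{C'}$ acts through $\K_0(S'^{hC'})_{(p)}=\Z_{(p)}$, where it equals
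its cardinality $0$. Proposition~\ref{prop:isotropy} now gives
$F(\B)\simeq F(\B')_{h\Delta}$ and
$\Phi_H\B\simeq(\Phi_H\B')_{h\Delta}$, which reduces us to the first case.
\end{proof}

By Lemma~\ref{lem:localizing} and \textbf{K1} there is a unique lax
symmetric monoidal transformation $N_H\co F(\A)\to\Phi_H(\A^{\otimes m})$.
By naturality it takes the class of an object $x$ to the class of
$x^{\otimes m}$.

\begin{Def}
For a local tensor category $\C$, the \emph{Adams operation} $\psi^m$ is
the ring map
\[
F(\C)\xrightarrow{N_H}\Phi_H(\C^{\otimes m})\xrightarrow{\otimes}
\Phi_H\C\xleftarrow{\simeq}F(\C).
\]
\end{Def}

Restriction from $\Sigma_m$ to $H$ shows that $\psi^m$ does not depend
on the admissible group $H$. Clearly $\psi^1$ is the identity.

\begin{Lem}\label{lem:composition}
There is a homotopy of ring maps $\psi^\ell\psi^m\simeq\psi^{\ell m}$,
natural in $\C$.
\end{Lem}

\begin{proof}
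The wreath product $H=\Sigma_m\wr\Sigma_\ell$ is admissible in
$\Sigma_{\ell m}$. For a local category $\B$ with $\Sigma_m$-action
consider
\[
\nu\co F(\B^{h\Sigma_m})\xrightarrow{N_{\Sigma_\ell}}
\Phi_{\Sigma_\ell}\big((\B^{h\Sigma_m})^{\otimes\ell}\big)\to
\Phi_H(\B^{\otimes\ell}).
\]
For the unit category, $\nu$ takes a $\Sigma_m$-set $Z$ to $Z^\ell$. An
$\ell m$-cycle has as many fixed points on $Z^\ell$ as an $m$-cycle has
on $Z$. So the idempotent $\nu(e_m)$ restricts to $1$ in $\Phi^C$, and
hence equals $1$. Therefore $\nu$ factors multiplicatively through
$\Phi_{\Sigma_m}\B$.

For $\B=\A^{\otimes m}$ we get $\nu N_{\Sigma_m}\simeq N_H$ by
uniqueness. For $\B=\C$ with the trivial action, $\nu$ followed by the
multiplication $\C^{\otimes\ell}\to\C$ is $\psi^\ell$, under the
equivalences of Lemma~\ref{lem:inflation}. Now apply the naturality of
$\nu$ to the multiplication $\C^{\otimes m}\to\C$.
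\end{proof}

\section{Symmetric powers and cells}\label{sect:cells}

Symmetric powers of categories were introduced by Ganter and
Kapranov~\cite{GK}. The next theorem has a counterpart for Hochschild
homology, in which all cycle lengths contribute, see~\cite{No}.

\begin{Thm}\label{thm:sym}
Let $\C$ be a local tensor category, $X$ a spectrum, and $\A$ a category
with $U(\A)\simeq X\otimes\mathbf1$. Let $a$ be the composite
$X\to\K(\A)\to F(\C\otimes\Sym\A)$. Then the maps $\psi^ma$ induce an
equivalence of graded $F(\C)$-algebras
\[
F(\C)\otimes\Sym\Big(\bigoplus_{p\nmid m}X\Big)\xrightarrow{\simeq}
F(\C\otimes\Sym\A),
\]
where the $m$th copy of $X$ has weight $m$.
\end{Thm}

\begin{proof}
By construction $\psi^ma$ factors through $F(\C\otimes\Sym^m\A)$, so the
map is graded.

\emph{First step.} We reduce to $\A=\Perf(S)$. By
Proposition~\ref{prop:isotropy} the target in weight $r$ is a finite sum
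of homotopy orbits of the functors $\Phi^C(\C\otimes\A^{\otimes r})$. By
Lemma~\ref{lem:localizing} each of these is the diagonal of a functor
with one variable for each $C$-orbit, localizing in every variable. Thus
both sides invert $U$-equivalences, and by \textbf{K1} our map is a
natural transformation of functors of $X$. In weight $r$ both functors
are $r$-excisive and preserve sifted colimits, and so does the cofiber.

Suppose that the cofiber vanishes on finite wedges of copies of $S$. By
sifted colimits it vanishes on connective spectra. Excision expresses
its value at $X$ as a limit of values at wedges of copies of $\Sigma X$,
so it vanishes on bounded below spectra. By filtered colimits it
vanishes everywhere. Finally $\Sym$ takes sums to tensor products, and
$\C$ is arbitrary, so a single copy of $S$ suffices.

\emph{Second step.} Let $\A=\Perf(S)$, and write
$\C[H]=\C\otimes\Perf(S[H])$. The target is
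$\bigoplus_rF(\C[\Sigma_r])$. We claim that $y_m=\psi^ma$ generates
$e_mF(\C[\Sigma_m])$, which by Lemma~\ref{lem:inflation} is a free
$F(\C)$-module of rank one.

The object $a^{\otimes m}$ of $\C[\Sigma_m]^{h\Sigma_m}$ is the regular
bimodule. Tensoring it with a $\Sigma_m$-set on the left or on the right
gives the same result. So $y_m$ lies in the summand cut out by $e_m$.
The tensor functor $\C\otimes\Sym\A\to\C$ with $a\mapsto\mathbf1$ takes
$y_m$ to $\psi^m1=1$. Hence $y_m$ is a generator.

\emph{Final step.} The conjugacy classes of tame subgroups
$C\subseteq\Sigma_r$ correspond to the partitions $r=\sum r_mm$ into
parts prime to $p$. Given one, put $J=\prod\Sigma_m^{r_m}$ and
$V=\prod\Sigma_{r_m}$. We have an extension
\[
1\to W_JC\to W_{\Sigma_r}C\to V\to1.
\]
Applying the second step once for each part, we see that the
$V$-equivariant map $\prod y_m^{r_m}\co F(\C)\to F(\C[J])$ is an
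equivalence onto the summand $(\Phi^C\C)_{hW_JC}$. Its homotopy orbits
identify $F(\C)\otimes BV_+$ with the summand
$(\Phi^C\C)_{hW_{\Sigma_r}C}$ of $F(\C[\Sigma_r])$. The sum of these maps
over all partitions is the map of the theorem in weight $r$.
\end{proof}

\begin{Prop}\label{prop:cell}
Let $\C$ be a local tensor category and $f\co X\to\K(\C)$ a map of
spectra. There are a tensor functor $\C\to\C/f$ and a nullhomotopy
$\theta$ of $X\to\K(\C/f)$ such that the nullhomotopies $\psi^m\theta$
of the maps $\psi^mf$ induce an equivalence
\[
F(\C)\otimes_{\Sym(\bigoplus_mX)}LS\xrightarrow{\simeq}F(\C/f).
\]
\end{Prop}

\begin{proof}
In the situation of Lemma~\ref{lem:filtration}.ii), assume that $\D$ is
local and that $U(\A'')$ is a spectrum tensored with $\mathbf1$. We
apply Theorem~\ref{thm:sym} to the filtration quotients. For any tensor
functor $\D\to\D'$ this gives
\begin{equation}\label{eq:kunneth}
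F(\D')\otimes_{F(\D)}F(\D\langle\A\rangle)\simeq F(\D'\langle\A\rangle).
\end{equation}
It also shows that $F(\D)\simeq F(\D\langle\A\rangle)$ if $U(\A'')=0$.

By \textbf{K1} we can represent $f$ by functors $\A'\to\B\supseteq\C$
with $U(\A')\simeq X\otimes\mathbf1$ and $U(\B/\C)=0$. Put
$\D'=\C\otimes_{\Sym\C}\Sym\B$. Then $F(\C)\simeq F(\D')$, and $f$ is
now induced by a functor $\A'\to\D'$. Let $\A$ be the category of
$\aleph_1$-compact objects in $\Ind\A'$. It has countable sums, so
$U(\A)=0$. Define $\C/f=\D'\langle\A\rangle$, and let $\theta$ be the
factorization through $\K(\A)=0$.

Now use~\eqref{eq:kunneth} with $\D=\Sl\otimes\Sym\A'$. By
Theorem~\ref{thm:sym} the map $F(\D)\to F(\D\langle\A\rangle)$ is the
augmentation $R\otimes\Sym(\bigoplus_mX)\to R$. The result follows.
\end{proof}

\begin{Cor}\label{cor:unlocalize}
Every local tensor category $\C$ admits a tensor functor to a category
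$\D$ with $\K(\D)\simeq F(\D)\simeq F(\C)$.
\end{Cor}

\begin{proof}
Put $\C_0=\C$. Let $f_i\co I_i\to\K(\C_i)$ be the fiber of
$\K(\C_i)\to F(\C_i)$, and put $\C_{i+1}=\C_i/f_i$. Since $LI_i=0$ we
have $F(\C_i)\simeq F(\C_{i+1})$. The map $I_i\to I_{i+1}$ factors
through the $K(h)$-local spectrum $\Sigma^{-1}F(\C_{i+1})$, so it is
null. Take $\D$ to be the colimit of the $\C_i$.
\end{proof}

For a $K(h)$-local $F(\C)$-algebra $B$, let $\psi^{m*}B$ be its base
change along $\psi^m$. Given a tensor functor $\C\to\D$ and an algebra
map $u\co B\to F(\D)$, the composite $\psi^mu$ defines an algebra map
$\psi^{m*}B\to F(\D)$.

\begin{Prop}\label{prop:free}
Let $\C$ be a local tensor category. For every $K(h)$-local
$F(\C)$-algebra $B$ there are $\C\to\D$ and $u\co B\to F(\D)$ such that
the maps $\psi^mu$ induce an equivalence
\[
\bigotimes_{p\nmid m}\psi^{m*}B\xrightarrow{\simeq}F(\D).
\]
The tensor product is taken over $F(\C)$.
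\end{Prop}

\begin{proof}
Put $B_0=F(\C)$. Given $B_i\to B$ with fiber $Z_i$, put
$B_{i+1}=B_i\otimes_{\Sym Z_i}LS$. As a map of spectra over $B$, the map
$B_i\to B_{i+1}$ factors through $B$. So $B$ is the colimit of the $B_i$.

Suppose that $\D_i$ and $u_i$ solve the problem for $B_i$. Let $X$ be the
pullback of $Z_i\to F(\D_i)\leftarrow\K(\D_i)$, and $f$ its projection to
$\K(\D_i)$. Then $LX\simeq Z_i$. Put $\D_{i+1}=\D_i/f$, and use $\theta$
to extend $u_i$ over $B_{i+1}$. By Proposition~\ref{prop:cell} this
solves the problem for $B_{i+1}$. Now pass to the colimit.
\end{proof}

\section{The $K$-theory of the local sphere}\label{sect:sphere}

Put $q=p^h$. Let $\GG$ be the Honda formal group over $k$, so that
$[p](x)=x^q$ in any coordinate, and let $G=\operatorname{Aut}(k,\GG)$.
For a perfect field $\kappa\supseteq k$ we have the Lubin--Tate spectrum
$E(\kappa)$. The ring maps between such spectra form discrete sets, and
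correspond to the maps of pairs consisting of a field and a formal
group. Let $\mm$ be the maximal ideal of $\pi_0E$. A $K(h)$-local
$E$-algebra whose reduction modulo $\mm$ is even with $\pi_0=\kappa$ is
equivalent to $E(\kappa)$, see~\cite[Section~5]{Lu}.

Let $x\in\pi_0E^{hS^1}$ be a coordinate, and put $P=L(E^{hS^1}[x^{-1}])$.
The degree $p$ map of the circle induces an endomorphism $\varphi=[p]^*$
of $P$. On $\pi_0P/\mm=k((x))$ it is the $q$th power map. So the colimit
of $P$ along $\varphi$ is $E(M)$, where $M$ is the perfection of
$k((x))$. We write $(-)^\varphi$ for the equalizer of $\varphi$ and the
identity. Then $P^\varphi\simeq E(M)^\varphi$.

Give $e=\tau_{\geq0}E$ the trivial cyclotomic structure, and let $X$ be
a cyclotomic $e$-algebra with $LX=0$. Then $\can$ is a
$K(h)$-equivalence. Hence $P_X=L(X^{hS^1})$ has an endomorphism
$\can^{-1}\varphi$, again denoted $\varphi$, and $P_X^\varphi=L\TC(X)$.
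The map $E^{hS^1}=L(e^{hS^1})\to P_X$ commutes with $\varphi$. It inverts
$x$, since the cofiber of $x$ on $P_X$ is $LX$. We get a natural
$\varphi$-equivariant map of $E$-algebras
\[
j_X\co P\to P_X.
\]
For $X=e\otimes\THH(s)$ we have $P_X^\varphi\simeq E\otimes R$ by
\textbf{K2} and \textbf{K4}.

\begin{Prop}\label{prop:sphere}
For $X=e\otimes\THH(s)$, the map $j_X$ induces a $G$-equivariant
equivalence $P^\varphi\simeq E\otimes R$.
\end{Prop}

The model for this statement is the description of $\TC(\Z)$ by
Devalapurkar and Raksit~\cite{DR}. Tate constructions were used to
detect redshift by Yuan~\cite{Yu}. A higher Beilinson square due to
Devalapurkar, Heuts and Schlank is announced in~\cite{DHLY}. It may well
contain the proposition, for which we claim no priority.

\begin{proof}
We use the shift $\sh Z=\tau_{\geq0}(Z^{tC_p})$ of~\cite{NS}. The
Frobenius of $Z$ lifts to a cyclotomic map $Z\to\sh Z$, and the
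Frobenius of $\sh Z$ is the composite
$\sh Z\to Z^{tC_p}\to(\sh Z)^{tC_p}$. Put $Y=\sh e$. It is $T(h)$-acyclic
by \textbf{K3}.

\emph{First claim.} The map $j_Y$ is an equivalence on colimits along
$\varphi$, and hence on equalizers.

The map $Y^{hS^1}\to(e^{tC_p})^{hS^1}=e^{tS^1}$ has bounded above fiber.
It identifies $P_Y$ with $P$ in such a way that $j_Y$ becomes $[p]^*$.
Modulo $\mm$, the map $j_Y$ is thus the inclusion of the $q$th powers in
$k((x))$. The endomorphism $\varphi$ of $P_Y$ is the $q$th power map on
this subfield, hence on the whole field. The claim follows.

\emph{Second claim.} There are a connective $T(h)$-acyclic ring $A$ and
a map of cyclotomic rings $\THH(A)\to Y$.

The ring $\THH(A)$ is the free ring with $S^1$-action on $A$, and its
Frobenius extends the Tate diagonal~\cite[Section~IV.2]{NS}. So a
cyclotomic ring map $\THH(A)\to Y$ is a ring map from $A$ to the
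equalizer of $\varphi$ and
\[
Y\to(Y^{\otimes p})^{tC_p}\to Y^{tC_p}.
\]
Here $Y^{\otimes p}\to Y$ is the $C_p$-equivariant extension of the
identity. Let $A$ be the connective cover of this equalizer. It is
$T(h)$-acyclic since $Y$ and the $Y$-algebra $Y^{tC_p}$ are.

\emph{Third claim.} The map $L\TC(Y)\to L\TC(Y\otimes\THH(s))$ is an
equivalence.

Consider the cyclotomic spectra $Z$ for which
\[
L\TC(Z\otimes\THH(A))\to L\TC(Z\otimes\THH(A)\otimes\THH(s))
\]
is an equivalence. By \textbf{K4} they are closed under colimits. They
include $\THH(S[t])$ by \textbf{K2}, because $A[t]\to A[t]\otimes s$ is a
$T(n)$-equivalence between $T(h)$-acyclic rings. So they include the
summand $Z_0=\bigoplus_i\Sigma^\infty_+S^1/C_{p^i}$.

The spectrum of maps $Z_0\to Z$ is $\operatorname{TR}(Z)$,
compare~\cite{AN}. It is the limit of a tower over $Z$ with connective
fibers $Z_{hC_{p^i}}$, so it surjects onto $\pi_0Z$. Every $Z$ can
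therefore be built from $Z_0$ by attaching cells, and we may take $Z=Y$.
Since $Y$ is a $\THH(A)$-module, the map of the claim is a retract of
the displayed one.

\emph{Final claim.} The map $b\co X\to Y\otimes\THH(s)$ is an
equivalence on $L\TC$.

The map $X\to\sh X$ factors through $b$, because $\sh$ is lax monoidal.
Its cofiber $Q$ has null Frobenius, by the definition of the shift, and
$LQ=0$. So $L\TC(Q)=L\Sigma Q_{hS^1}=0$, and $L\TC(b)$ is split injective.
By the first and third claims the composite $L\TC(b)\circ j_X^\varphi$
is an equivalence. This proves the claim and the proposition.
\end{proof}

Let $M'$ be the maximal pro-$p$ Galois extension of $M$, with Galois
group $\Gamma$. This is a free pro-$p$ group of infinite
rank~\cite[II.2.2]{Se}, so its center is trivial. The group $G$ acts
faithfully on $M$. The automorphisms of $M'$ which extend elements of
$G$ form a group $\tilde G$, an extension of $G$ by $\Gamma$. It is
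profinite, since by Krasner's lemma a finite separable extension of
$k((x))$ has only finitely many $G$-conjugates. When these groups act on
spectra we regard them as discrete.

The map $y\mapsto y^q-y$ on $M'$ is onto with kernel $k$, so
$E\simeq E(M')^\varphi$. Define ring maps
\[
\iota\co R\to E\otimes R\simeq E(M)^\varphi\to E(M)
\quad\text{and}\quad
\epsilon\co R\to E(M)^\varphi\to E(M')^\varphi\simeq E.
\]
By construction $\iota$ is a homotopy fixed point for $G$ and $\varphi$,
and $\epsilon$ is a homotopy fixed point for $\tilde G$.

\begin{Lem}\label{lem:galois}
The $E$-linear extension $E\otimes R\to E$ of $\epsilon$ is a filtered
colimit of Galois extensions, whose groups are the finite quotients of
$\Gamma$. In particular
$E\otimes_{E\otimes R}E\simeq\Cont(\Gamma,E)$.
\end{Lem}

\begin{proof}
If $M''\subseteq M'$ is finite Galois over $M$, its Galois group acts on
$E(M'')^\varphi$ with homotopy fixed points $E(M)^\varphi$. An action of
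a finite $p$-group on a $K(h)$-local $E$-algebra is always Galois over
its homotopy fixed points, by the affineness theorem of Hopkins and
Lurie~\cite[Theorem~5.4.3]{HL}. Now take the colimit over $M''$.
\end{proof}

Let $\alpha_m$ be the automorphism of $E(\kappa)$ which is the identity
on $\kappa$ and multiplies $\pi_2$ by $m$. It commutes with all maps
between these Lubin--Tate spectra.

\begin{Lem}\label{lem:trace}
The ring maps $\iota\psi^m$ and $\alpha_m\iota$ from $R$ to $E(M)$ are
homotopic.
\end{Lem}

\begin{proof}
Let $C=\langle\sigma\rangle$ have order $m$. For a category $\B$ with
$C$-action, the twisted cyclic bar construction gives a spectrum
$\THH(\B;\sigma)$ with $S^1$-action, symmetric monoidal in $\B$,
see~\cite{ABGHLM}. For the trivial action it is the restriction
$m^*\THH(\B)$ along the degree $m$ map of the circle. For
$\B=\A^{\otimes m}$ it is $\THH(\A)$, by edgewise subdivision. We work
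$p$-locally, so that $m^*\co Z^{hS^1}\to(m^*Z)^{hS^1}$ is an equivalence
for every $Z$, and $\B_{hC}\simeq\B^{hC}$.

The trace and the equivariant functor $\B^{hC}\to\B$ give
\[
\tau\co\K(\B^{hC})\to(m^*\THH(\B^{hC}))^{hS^1}\to\THH(\B;\sigma)^{hS^1}.
\]
On a finite $C$-set the underlying map counts the fixed points of
$\sigma$, so $\tau(e_C)=1$. The proof of Lemma~\ref{lem:localizing}
shows that $e_C\K((\A^{\otimes m})^{hC})$ is a localizing invariant of
$\A$. It therefore receives a unique multiplicative map from $\K(\A)$.
By uniqueness this map localizes to the restriction of $N_{\Sigma_m}$,
and its composite with $\tau$ is the trace.

Let $A$ be the ring of the second claim above, and put
$X=e\otimes\THH(A)$. By \textbf{K2} the functors $L\K$ and $F$ agree on
$\Perf(A)$ and on $\Perf(A)^{hC}$. The multiplication
$A^{\otimes m}\to A$ induces an equivariant ring map
$\THH(A)\to m^*\THH(A)$. Composing with the inverse of $m^*$, we get an
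$E$-algebra endomorphism $\lambda$ of $P_X$. It satisfies
\[
\lambda j_X\simeq j_X[1/m]^*\qquad\text{and}\qquad
\lambda\circ\tr\simeq\tr\circ\,\psi^m\co L\K(A)\to P_X,
\]
the second by the naturality of $\tau$.

By the naturality of $j$ for the maps $s\to s\otimes A\leftarrow A$, the
restriction of $\tr$ to $R$ is the composite of $R\to P$ with $j_X$. By
the first claim the map $X\to Y$ gives a map $P_X\to E(M)$ under $P$.
Applying it, we find $\iota\psi^m\simeq[1/m]^*\iota$.

Finally, let $\gamma$ be the central element of $G$ which multiplies
$\pi_2E$ by $m$. It takes $x$ to $[m](x)$. So $[1/m]^*\gamma$ is the
identity on $M$, and equals $\alpha_m$. Since $\gamma\iota\simeq\iota$,
we are done.
\end{proof}

Write $\M(\kappa)$ for the space of ring maps $R\to E(\kappa)$. It has
self-maps $\sigma_m(f)=\alpha_m^{-1}f\psi^m$, which commute with all maps
between the $E(\kappa)$.

\begin{Prop}\label{prop:rigid}
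The component $\N$ of $\epsilon$ in $\M(k)$ is $G$-stable and equivalent
to $B\Gamma$. Each $\sigma_m$ preserves $\N$, and its restriction is
$G$-equivariantly homotopic to the identity. These homotopies are unique
up to contractible choice, and are compatible with those of
Lemma~\ref{lem:composition}.
\end{Prop}

\begin{proof}
The component is $G$-stable because $\epsilon$ is fixed by $\tilde G$.
The loop space of $\M(\kappa)$ at the image of $\epsilon$ is the space
of $E$-algebra maps $E\otimes_{E\otimes R}E\to E(\kappa)$. By
Lemma~\ref{lem:galois} it is the set $\Gamma$. So the $\Gamma$-invariance
of $\epsilon$ defines an equivalence $c\co B\Gamma\to\N$, and $\N$ maps
by an equivalence onto a component $\N'$ of $\M(M')$.

Let $\Gamma\times\Z$ act on $\M(M')$, the second factor through
$\varphi$. The equivalence $\N\simeq\N'$ trivializes the action on $\N'$.
The homotopy fixed points over $\N'$ are therefore classified by the
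conjugacy classes of homomorphisms $\Gamma\times\Z\to\Gamma$. Consider
\[
\M(M)^{h\Z}\to\M(M')^{h(\Gamma\times\Z)}\simeq\Map(B\Gamma,\M(k)).
\]
It takes $\iota$ to $c$, whose homomorphism is the projection, and it
takes $\sigma_m\iota$ to $\sigma_mc$. By Lemma~\ref{lem:trace} the
points $\iota$ and $\sigma_m\iota$ are homotopic in $\M(M)$. So after
conjugation the homomorphism of $\sigma_m\iota$ is the identity on
$\Gamma$. It must then take $\Z$ into the center of $\Gamma$, which is
trivial. Hence $\sigma_mc\simeq c$.

Since $\Gamma$ has trivial center, the identity component of
$\Map(\N,\N)$ is contractible, and so are its homotopy $G$-fixed points.
This gives the remaining statements.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sect:proof}

Call a map $A\to B$ of $K(h)$-local rings \emph{\'etale} if the space of
$A$-algebra maps from $B$ to any $K(h)$-local $A$-algebra is discrete.
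Equivalently, $B\otimes_{B\otimes_AB}B\simeq B$. No finiteness is
required. Such maps are closed under composition, base change, tensor
products and filtered colimits. They are detected by faithful base
change, and they include the Galois extensions~\cite[Section~9.2]{Ro}.

\begin{Def}
Let $\C$ be a local tensor category. An \emph{Adams structure} on an
$F(\C)$-algebra $B$ consists of ring maps $\psi^m_B\co B\to B$ lying
over the $\psi^m$, with $\psi^1_B$ the identity, such that the homotopies
of Lemma~\ref{lem:composition} extend to homotopies
$\psi^\ell_B\psi^m_B\simeq\psi^{\ell m}_B$.
\end{Def}

We ask for no higher coherence. The general form of our result is:

\begin{Thm}\label{thm:general}
Let $\C$ be a local tensor category and $B$ an \'etale $F(\C)$-algebra.
There is a tensor functor $\C\to\D$ with $\K(\D)\simeq B$, as algebras
over $\K(\C)$, if and only if $B$ admits an Adams structure.
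\end{Thm}

\begin{proof}
If $\D$ exists, its Adams operations form an Adams structure.

Conversely, choose $\D_1$ and $u\co B\to B'=F(\D_1)$ as in
Proposition~\ref{prop:free}. The maps $\psi^m_B$ define an algebra map
\[
\mu\co B'=\bigotimes_m\psi^{m*}B\to B
\qquad\text{with}\qquad\mu\psi^mu\simeq\psi^m_B.
\]
Both $B$ and $B'$ are \'etale over $F(\C)$, and $\mu u$ is the identity.
So precomposition with $\mu$ is an injection between discrete mapping
spaces. This means that $B$ is an idempotent $B'$-algebra.

We claim that $\mu\psi^\ell\simeq\psi^\ell_B\mu$. Since $B'$ is a
coproduct, we can check this after composing with each $\psi^mu$,
provided that the homotopies lie over the given ones on $F(\C)$. There
the claim reads $\psi_B^{\ell m}\simeq\psi^\ell_B\psi^m_B$, which holds
by assumption.

Now apply Proposition~\ref{prop:free} a second time, to $\D_1$ and the
$B'$-algebra $B$. We get a tensor category $\D_2$ such that $F(\D_2)$ is
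the tensor product over $B'$ of the base changes of $B$ along the Adams
operations of $B'$. These base changes are idempotent $B'$-algebras, and
by the claim each of them maps to $B$. One of them is $B$ itself. So
$F(\D_2)\simeq B$, and Corollary~\ref{cor:unlocalize} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Part i).} We apply Theorem~\ref{thm:general} to $\Perf(\Sl)$. Let
$H\subseteq G$ be finite of order prime to $p$, and put $T=E^{hH}$. By
the Schur--Zassenhaus theorem $H$ lifts to $\tilde G$. So $\epsilon$
becomes a point of $\N^{hH}$, that is, a ring map $R\to T$.

We check that it is \'etale. The map $LS\to T$ is \'etale, because
$E\otimes T\simeq\Cont(G/H,E)$ by~\cite{DH}. Hence so is
$R\to T\otimes R$. The map $T\otimes R\to T$ becomes the \'etale map of
Lemma~\ref{lem:galois} after the faithful base change $T\to E$.

Put $\psi^m_T=\alpha_m$. Evaluating the homotopies of
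Proposition~\ref{prop:rigid} at $\epsilon\in\N^{hH}$, we get homotopies
$\alpha_m\epsilon\simeq\epsilon\psi^m$ compatible with
Lemma~\ref{lem:composition}. This is an Adams structure on $T$.

For a perfect field $\kappa$, the map $E\to E(\kappa)$ is \'etale since
the Hochschild homology of $\kappa$ over $k$ is $\kappa$. The
automorphisms $\alpha_m$ extend the Adams structure of $E$ to $E(\kappa)$.

\emph{Part ii).} Let $O$ be the $p^\infty$-cyclotomic extension of $LS$.
It is pro-Galois with group $\Z_p^\times$. There is a ring map
$w\co O\to E$, and $gw=w\chi(g)$ for a continuous surjection
$\chi\co G\to\Z_p^\times$, see~\cite{CSY}. Cyclotomic
redshift~\cite[Theorem~B]{BMCSY}, together with \textbf{K2}, says that
\[
R'=L\K(KU_p)\simeq R\otimes O.
\]
We make $E$ an $R'$-algebra by means of $\epsilon$ and $w$. It is \'etale,
as $E$ and $R'$ are both \'etale over $R$.

The ring $E\otimes R=E(M)^\varphi$ has no nontrivial idempotents. So the
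idempotents of $E\otimes R'$ are functions on $\Z_p^\times$. Those coming
from $R'$ are $G$-invariant, hence constant. Thus $R'$ is connected, and
the restriction of $\psi^m$ to $O$ is the canonical map twisted by a
unique element $d_m\in\Z_p^\times$. By Lemma~\ref{lem:composition} we have
$d_{\ell m}=d_\ell d_m$.

Since $p$ is odd, some closed procyclic subgroup of $\tilde G$ maps onto
$\Z_p^\times$. In this subgroup we choose, first for primes $m$ and then
multiplicatively, elements $g_m$ with $\chi(\alpha_mg_m)=d_m$. Put
$\psi^m_E=\alpha_mg_m$. The point $\epsilon$ is fixed by $\tilde G$, and
the homotopies of Proposition~\ref{prop:rigid} are equivariant. So the
maps $\psi^m_E$ form an Adams structure over $R$. They are compatible
with $w$ by the choice of the $g_m$, and the space of ring maps $O\to E$
is discrete. Hence they form an Adams structure over $R'$. Apply
Theorem~\ref{thm:general} to $\Perf(KU_p)$.

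\emph{Part iii).} For $p\geq5$, apply part i) to each factor in
Example~\ref{exa:tmf} and take the product of the resulting categories.

Let $p$ be $2$ or $3$, and write $T=L_{K(2)}\TMF=E^{hH}$. If $T$ is the
$K$-theory of a local tensor category, then $T$ is an $R$-algebra. It is
therefore a retract of $T\otimes R$. By \textbf{K3} and
Proposition~\ref{prop:sphere},
\[
T\otimes R\simeq(E\otimes R)^{hH}\simeq\big(E(M)^{hH}\big)^\varphi.
\]
The group $H$ acts faithfully on the residue field $M$, so it has no
higher cohomology with coefficients in $\pi_*E(M)$. Thus the homotopy of
$E(M)^{hH}$ is even and torsion free, and the even homotopy groups of
the equalizer inject into it. This contradicts the existence of the
classes $\eta^2$ and $\beta_1$ in $\pi_*T$.
\end{proof}

\end{document}
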